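\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{assumption}{(A)}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\F}{\mathscr F}
\newcommand{\M}{\mathscr M}
\newcommand{\G}{\mathcal G}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tchi}{\tilde\chi}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\title{\large\bf Continuity of the integrated density of states in every dimension\\ under polynomial mixing}
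\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the integrated density of states of $-\Delta+V$ on $\R^d$ is log-H\"older continuous at all energies, in every dimension, if $V$ is a bounded stationary field whose $\beta$-mixing coefficients decay like $r^{-s}$ for some $s>d-4$. Every exponent below $1-d/(s+4)$ is admissible. No smoothness, monotonicity or independence is required. The same result holds for smooth potentials that are stationary under a lattice only. This answers Simon's continuity problem for these potentials. The examples include Boolean models with heavy-tailed radii, random tessellations and random displacement models with dependent displacements.
\end{abstract}

{\it Keywords}: random Schr\"odinger operator, integrated density of states, $\beta$-mixing, complex quasi-momentum, Feshbach map, noncommutative Khintchine inequality

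{\it Mathematics Subject Classification (2020)}: Primary 35J10, 82B44; Secondary 47B80, 60G60.

\section{Introduction}
Let $V$ be a bounded stationary random field on $\R^d$, $H:=-\Delta+V$ and $\Lambda:=[0,1[^d$. The \emph{density of states measure} of $H$ is defined by
\[
 n(B):=\EE\bigl[\tr\bigl(\1_\Lambda\1_B(H)\1_\Lambda\bigr)\bigr],\qquad B\subset\R\ \text{Borel},
\]
and $E\mapsto n(]-\infty,E])$ is the \emph{integrated density of states} (IDS in short). Craig and Simon \cite{CS1,CS2} proved its log-H\"older continuity for $d=1$, and for lattice operators in all dimensions. Continuity for multidimensional continuum operators is Problem~14 in Simon's list \cite{Si}. The closest predecessor of our results is the following theorem.

\begin{thm}[{Bourgain--Klein \cite[Theorem~1.1]{BK}}]\label{thm:BK}
Let $d\le3$ and $E_0\in\R$. Then for $E\le E_0$ and $\eps\in]0,1/2]$,
\[
 n([E,E+\eps])\le C(\log\eps^{-1})^{-\kappa_d},\qquad \kappa_1=1,\quad\kappa_2=1/4,\quad\kappa_3=1/8.
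\]
\end{thm}

\noindent
The restriction $d\le3$ comes from the exponent $4/3$ in quantitative unique continuation. In higher dimensions, continuity for random potentials is usually derived from a Wegner estimate, as in the next theorem.

\begin{thm}[{Combes--Hislop--Klopp \cite{CHK}}]\label{thm:CHK}
Let $V=\sum_{k\in\Z^d}q_ku(\cdot-k)$, where $u\ge0$ is bounded, compactly supported and bounded away from zero on a ball. If the $q_k$ are bounded, independent and identically distributed without atoms, then the IDS is continuous.
\end{thm}

\noindent
Germinet and Klein \cite{GK} allow atoms at energies where the multiscale analysis applies. Hislop and Klopp \cite{HK} allow $u$ to change sign at low energies. These results rely on the particular form of the potential.

Our first main theorem (Theorem~\ref{Th1}) gives log-H\"older continuity in every dimension and at every energy. It applies to all bounded $\R^d$-stationary fields with a polynomial mixing rate of order greater than $d-4$. Our second main theorem (Theorem~\ref{Th2}) is its counterpart for smooth $\Z^d$-stationary fields.

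We describe the method and its sources. As Thomas \cite{Th} did for periodic potentials, we give the quasi-momentum a large imaginary part $\tau$. A subharmonicity argument in the spirit of \cite{CS1,Br} reduces the problem to showing that the resulting operator has few small singular values. The free symbol is of order one on a set of volume about $\tau^{d-4}$ around a sphere of codimension two, as is familiar from inverse problems \cite{SU,HT}. This volume is small only for $d\le3$.

We therefore shrink the set repeatedly by a variant of the smooth Feshbach map \cite{BCFS}. At each step the mean of the effective potential is absorbed into the symbol, as in the renormalization of Fermi surfaces \cite{FST}. The fluctuation is estimated by a trace inequality of Agmon--H\"ormander type \cite{AH} and the noncommutative Khintchine inequality, which Black, Drogin and Hern\'andez \cite{BDH} applied to weakly disordered operators. In codimension two, the gain matches the loss from shrinking the set. Finally, we cut out the regions where the fluctuation is too large. This costs only an operator of small rank per unit volume, which is why polynomial mixing suffices.

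Section~\ref{sec:pre} contains the assumptions and basic tools, and Section~\ref{sec:main} the main theorems. In Section~\ref{sec:crit} we state a criterion for continuity and a theorem verifying it. All proofs of theorems are in Section~\ref{sec:proof}. Section~\ref{sec:ex} is devoted to examples.

\section{Preliminary}\label{sec:pre}
From now on $d\ge2$. We set $D:=-i\nabla$, $U_yu:=u(\cdot+y)$ and $A^\rho:=\{x\mid\dist(x,A)\le\rho\}$. The open ball is denoted by $B_r(x)$ and the Lebesgue measure of $A$ by $|A|$.

Let $\Gamma$ be $\R^d$ or $\Z^d$, acting on a probability space $(\Omega,\F,\PP)$ by measure preserving maps $\vartheta_y$. We fix a bounded jointly measurable function $V:\Omega\times\R^d\to\R$ with $V(\vartheta_y\omega,x)=V(\omega,x+y)$ for $y\in\Gamma$. For a Borel set $A$, let $\F_A$ be the $\sigma$-field generated by $\int_AVf\,\d x$, $f\in L^1(\R^d)$. The coefficient $\beta(\F_A,\F_B)$ is the total variation distance between the joint law on $\F_A\otimes\F_B$ and the product of its marginals (see \cite{Bra}).

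\begin{assumption}[Stationarity]\label{A1}
One of the following holds.
\begin{enumerate}
\item[(a)] $\Gamma=\R^d$.
\item[(b)] $\Gamma=\Z^d$, $V(\omega,\cdot)$ is smooth, and $\sup_{\omega,x}|\partial_x^\alpha V|<+\infty$ for every $\alpha$.
\end{enumerate}
\end{assumption}

\begin{assumption}[Mixing of order $s\ge0$]\label{A2}
There are $a,C\ge0$ such that
\[
 \beta(\F_A,\F_B)\le C(\ell/r)^a\,r^{-s}
\]
whenever $1\le r\le\ell$, $\dist(A,B)\ge r$ and $A\cup B$ lies in a cube of side $\ell$.
\end{assumption}

\begin{defn}[Trace and rank per unit volume]
Let $\M$ be the von Neumann algebra of essentially bounded, weakly measurable families $T=(T_\omega)$ of operators on $L^2(\R^d)$ with $T_{\vartheta_y\omega}=U_yT_\omega U_y^{-1}$ for $y\in\Z^d$. Its norm is the essential supremum of $\|T_\omega\|$. For $T\ge0$, put $\Tr T:=\EE[\tr(\1_\Lambda T\1_\Lambda)]$. For $T\in\M$, let $\rk T$ be $\Tr$ of the projection onto $\overline{\Ran T}$.
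\end{defn}

By stationarity,
\[
 \Tr T^*T=\sum_{k\in\Z^d}\EE\|\1_{\Lambda+k}T\1_\Lambda\|_{\rm HS}^2=\Tr TT^*,
\]
so $\Tr$ is a trace. We have $n(B)=\Tr\1_B(H)$. If $g\in\M$ is a multiplication operator and $b\in L^2\cap L^\infty$, then
\begin{equation}\label{eq:HS}
 \Tr|g\,b(D)|^2=(2\pi)^{-d}\|b\|_2^2\;\EE\int_\Lambda|g|^2\d x .
\end{equation}
Inside probabilities and in the definitions of random sets, norms are taken for fixed $\omega$.

\begin{lem}\label{lem:rank}
Let $S,T\in\M$.
\begin{enumerate}
\item[\rm(1)] $\rk(S+T)\le\rk S+\rk T$ and $\rk(ST)\le\min\{\rk S,\rk T\}$.
\item[\rm(2)] If $F\in\M$ is a projection and $T$ is a.s.\ injective on $\Ran F$, then $\Tr F\le\rk T$.
\item[\rm(3)] $T=T'+T''$ for some $T',T''\in\M$ with $\rk T'\le4\Tr T^*T$ and $\|T''\|\le1/2$.
\end{enumerate}
\end{lem}

\begin{proof}
The polar decomposition gives $\rk T=\rk T^*$. This and the inequality $\Tr(F\vee F')\le\Tr F+\Tr F'$ for projections give (1). In (2), $(\ker TF)^\perp=\Ran F$, so $\Tr F=\rk(TF)$. For (3), take $T':=T\1_{]1/2,+\infty[}(|T|)$.
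\end{proof}

\begin{defn}[Range, bandwidth and mean]
Let $T\in\M$. We say that $T$ has \emph{range $\rho$} if it is covariant under all of $\Gamma$ and, for every bounded Borel set $A$, the operator $\1_AT$ equals $\1_AT\1_{A^\rho}$ and is $\F_{A^\rho}$-measurable. We say that $T$ has \emph{bandwidth $w$} if $\1_A(D)T\1_B(D)=0$ whenever $\dist(A,B)>w$. The \emph{mean} of $T$ is
\[
 \langle T\rangle:=\int_\Lambda U_y\,\EE[T]\,U_y^{-1}\d y .
\]
\end{defn}

Ranges add under products, and so do bandwidths. The mean commutes with all translations, so $\langle T\rangle=t(D)$ with $\|t\|_\infty\le\|T\|$. If $T$ has range $\rho$, then the convolution kernel of $t(D)$ is supported in $\overline{B_\rho(0)}$, and Bernstein's inequality gives
\begin{equation}\label{eq:Bern}
 \|\partial^\alpha t\|_\infty\le\rho^{|\alpha|}\|T\| .
\end{equation}
If moreover $\Gamma=\R^d$, then $\langle T\rangle=\EE[T]$.

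\begin{lem}\label{lem:NCK}
Let $X_1,\dots,X_l$ be independent centered random Hilbert--Schmidt operators, and let $\mu,q>0$. Suppose that almost surely
\[
 \Bigl\|\sum_iX_iX_i^*\Bigr\|\le\mu^2,\qquad\Bigl\|\sum_iX_i^*X_i\Bigr\|\le\mu^2,\qquad\sum_i\|X_i\|_{\rm HS}^2\le q\mu^2 .
\]
Then $\PP(\|\sum_iX_i\|>t\mu)\le C_m\,q\,t^{-2m}$ for all $t>0$ and all integers $m\ge1$.
\end{lem}

\begin{proof}
The noncommutative Khintchine inequality \cite{LP} states that for fixed $X_i$ and independent random signs $\epsilon_i$,
\[
 \EE_\epsilon\tr\Bigl|\sum_i\epsilon_iX_i\Bigr|^{2m}\le C_m\max\Bigl\{\tr\Bigl(\sum_iX_iX_i^*\Bigr)^m,\ \tr\Bigl(\sum_iX_i^*X_i\Bigr)^m\Bigr\}.
\]
The right-hand side is at most $C_mq\mu^{2m}$. Symmetrization and Markov's inequality finish the proof.
\end{proof}

\section{Main theorems}\label{sec:main}
In the first theorem the potential is only assumed to be bounded and measurable.

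\begin{thm}\label{Th1}
Suppose that {\bf(A)}\ref{A1}{\rm(a)} and {\bf(A)}\ref{A2} hold with $s>d-4$. Let
\[
 0<\kappa<1-\frac d{s+4}
\]
and let $I\subset\R$ be compact. Then there is $C>0$ such that
\begin{equation}\label{eq:main}
 n([E-\eps,E+\eps])\le C(\log\eps^{-1})^{-\kappa}\qquad\text{for all }E\in I,\ \eps\in]0,1/2].
\end{equation}
In particular, the IDS is continuous on $\R$.
\end{thm}

The second theorem concerns models built on a lattice.

\begin{thm}\label{Th2}
Theorem~\ref{Th1} remains true with {\bf(A)}\ref{A1}{\rm(b)} in place of {\bf(A)}\ref{A1}{\rm(a)}.
\end{thm}

\begin{cor}\label{cor}
Suppose that {\bf(A)}\ref{A1} holds and that {\bf(A)}\ref{A2} holds for every $s$, as it does when $V$ has a finite range of dependence. Then \eqref{eq:main} holds for every $\kappa\in]0,1[$.
\end{cor}

\begin{rem}
Condition {\bf(A)}\ref{A2} always holds with $s=0$. Thus Theorem~\ref{Th1} needs no mixing precisely in the dimensions covered by Theorem~\ref{thm:BK}. We do not settle Simon's problem for arbitrary ergodic potentials with $d\ge4$, and we do not claim that the threshold $d-4$ is optimal.
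\end{rem}

\section{A criterion for continuity}\label{sec:crit}
Fix a unit vector $\theta\in\R^d$ such that, for some $c>0$,
\begin{equation}\label{eq:dio}
 |\theta\cdot m|\ge c|m|^{-d}\qquad\text{for all }m\in2\pi\Z^d\setminus\{0\}.
\end{equation}
Almost every unit vector has this property, which is used only under {\bf(A)}\ref{A1}(b). For $z\in\mathbb C$, set
\[
 H_z:=-\Delta+2z\,\theta\cdot D+z^2+V\qquad\text{on }H^2(\R^d).
\]
The following criterion uses neither {\bf(A)}\ref{A1} nor {\bf(A)}\ref{A2}.

\begin{thm}\label{Th3}
Suppose $|V-E|\le M$. There are $\tau_0=\tau_0(M)$ and $C=C(d)$ with the following property. Let $\tau\ge\tau_0$, $b\ge1$, and let $\G,K,N\in\M$ satisfy
\begin{equation}\label{eq:par}
 \G(H_{i\tau}-E)=1+K+N\ \text{ on }H^2(\R^d),\qquad\|\G\|\le\tau^b,\qquad\|N\|\le1/2 .
\end{equation}
Then for all $\eps\in]0,1/2]$,
\[
 n([E-\eps,E+\eps])\le C\Bigl(\rk K+\frac{b\,\tau^d\log\tau}{\log\eps^{-1}}\Bigr).
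\]
\end{thm}

Most of the work goes into the next theorem.

\begin{thm}\label{Th4}
Suppose that {\bf(A)}\ref{A1} and {\bf(A)}\ref{A2} hold. Let $\eta>0$ and let $I\subset\R$ be compact. Then there are $b,\tau_1\ge1$ such that, for all $\tau\ge\tau_1$ and $E\in I$, \eqref{eq:par} holds for some $\G,K,N\in\M$ with
\[
 \rk K\le\tau^{d-4-s+\eta}.
\]
\end{thm}

\section{Proofs of the theorems and the corollary}\label{sec:proof}

\subsection{Proof of Theorem \ref{Th3}}
Replacing $V$ by $V-E$, we may assume $E=0$. Let $\Pi:=\1_{\{|\xi|\le10\tau\}}(D)$ and $\Pi^\perp:=1-\Pi$, so that $\Tr\Pi=C\tau^d$. For $|z|\le2\tau$ and $|\xi|\ge10\tau$ we have $\bigl||\xi|^2+2z\theta\cdot\xi+z^2\bigr|\ge|\xi|^2/2$. Hence, for large $\tau_0$, the operator $\Pi^\perp H_z\Pi^\perp$ has an inverse $Y(z)$ on $\Ran\Pi^\perp$. This inverse is holomorphic in norm and satisfies $\|Y(z)\|\le\tau^{-2}$. We extend it by zero on $\Ran\Pi$ and put
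\[
 \Phi(z):=\Pi-Y(z)V\Pi,\qquad S(z):=\Pi H_z\Pi-\Pi VY(z)V\Pi .
\]
Then $\|S(z)\|\le200\tau^2$. A direct computation gives, for $u\in H^2(\R^d)$,
\begin{equation}\label{eq:schur}
 H_z\Phi=S,\qquad\Pi^\perp u=Y(H_zu-V\Pi u),\qquad S\Pi u=\Pi(1-VY)H_zu .
\end{equation}
We first count the small singular values of $S(z)$. Write $F_z(t):=\Pi\,\1_{[0,t]}(|S(z)|)$.

\begin{lem}\label{lem:count}
We have $\Tr F_z(4\eps)\ge n([-\eps,\eps])$ for $z\in[-2\tau,2\tau]$, and $\Tr F_{i\tau}(\tau^{-b}/4)\le\rk K$.
\end{lem}

\begin{proof}
For real $z$ we have $H_z=e^{-iz\theta\cdot x}He^{iz\theta\cdot x}$, so $F:=\1_{[-\eps,\eps]}(H_z)$ satisfies $\Tr F=n([-\eps,\eps])$. Let $0\ne u\in\Ran F$. By \eqref{eq:schur}, $\|\Pi^\perp u\|\le\|u\|/2$ and $\|S\Pi u\|\le2\eps\|u\|\le4\eps\|\Pi u\|$. Hence $F_z(4\eps)u\ne0$, and Lemma~\ref{lem:rank}(2) gives the first assertion.

Now let $z=i\tau$, $v\in\Ran F_{z}(\tau^{-b}/4)$ and $u:=\Phi v$. Then $\|v\|\le\|u\|$. If $Ku=0$, then \eqref{eq:par} and \eqref{eq:schur} give
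\[
 \|u\|/2\le\|\G Sv\|\le\|v\|/4,
\]
so $v=0$. Thus $K\Phi$ is injective on $\Ran F_z(\tau^{-b}/4)$, and Lemma~\ref{lem:rank} gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th3}]
We work in the algebra $\Pi\M\Pi$, on which $\Tr$ is finite. Put $A(z):=S(z)/(200\tau^2)$ and
\[
 f(z):=\Tr\log\frac{A(z)^*A(z)+\eps^2}{2}\le0 .
\]
The function $f$ is subharmonic, because
\[
 \partial_{\bar z}\partial_zf=\eps^2\Tr\bigl[(A^*A+\eps^2)^{-1}(A')^*(AA^*+\eps^2)^{-1}A'\bigr]\ge0 .
\]
By Lemma~\ref{lem:count}, $f\le-2n([-\eps,\eps])\log\eps^{-1}$ on $[-2\tau,2\tau]$, and
\[
 f(i\tau)\ge-3\rk K\cdot\log\eps^{-1}-Cb\,\tau^d\log\tau .
\]
In the upper half of the disc $|z|<2\tau$, the harmonic measure of the diameter seen from $i\tau$ is an absolute constant $c>0$. Hence $f(i\tau)\le-2c\,n([-\eps,\eps])\log\eps^{-1}$. The two bounds on $f(i\tau)$ prove the theorem.
\end{proof}

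\subsection{Proof of Theorem \ref{Th4}}
Put $c_0:=3s+a+d+4$. Fix $\gamma\in]0,1/(d+3)]$ with $c_0\gamma<\eta$, and an integer $J\ge4$ with $(J-3)\gamma\ge s/2$. Set
\begin{equation}\label{eq:scales}
 h:=\tau^{\gamma/(4J)},\qquad\delta_j:=\tau^{(3-j)\gamma},\qquad R_j:=\tau/\delta_j,\qquad\lambda_j:=(h^2\tau^{-\gamma})^j .
\end{equation}
Throughout, $\tau$ is large, and constants do not depend on $\tau$ or on $E\in I$.

An element of $\M$ is called \emph{negligible} if its norm is $O(\tau^{-k})$ for every $k$. We write $S\simeq T$ if $S-T$ agrees on $H^2(\R^d)$ with $K+N$, where $K,N\in\M$, $N$ is negligible and
\[
 \rk K\le C\tau^{d-4-s+c_0\gamma}.
\]
By Lemma~\ref{lem:rank}, the elements $T\in\M$ with $T\simeq0$ are stable under addition. They are also stable under multiplication on either side by elements whose norm is at most a fixed power of $\tau$.

We fix a Schwartz function $\psi$ such that $x\mapsto\int e^{ix\cdot\xi}\psi(\xi)\d\xi$ is supported in $B_1(0)$ and equals $1$ near $0$. Put $\psi_t:=t^d\psi(t\,\cdot)$. All moments of $\psi$ of positive order vanish, so Taylor's formula gives
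\begin{equation}\label{eq:moll}
 \|g-g*\psi_t\|_\infty\le C_kt^{-k}\max_{|\alpha|=k}\|\partial^\alpha g\|_\infty\qquad\text{for every }k\ge1 .
\end{equation}

Let $p(\xi):=|\xi|^2-\tau^2+2i\tau\,\theta\cdot\xi$. We shall construct operators
\[
 L_j=p_j(D)+T_j,\qquad p_j=p+\sigma_j,\qquad 0\le j\le J-1,
\]
with deterministic symbols $\sigma_j$ and the following properties.
\begin{enumerate}
\item[(i)$_j$] $\|\sigma_j\|_\infty\le C$, and $\|\partial^\alpha\sigma_j\|_\infty\le C_\alpha\tau^{1-2\gamma}R_{j+1}^{|\alpha|-1}$ for $|\alpha|\ge1$.
\item[(ii)$_j$] $T_j$ has range $hR_j$, $\|T_j\|\le C\lambda_j$ and $\langle T_j\rangle=0$.
\item[(iii)$_j$] Under {\bf(A)}\ref{A1}(b), $T_j$ is the sum of a negligible operator and an element of $\M$ of bandwidth $h^{j+1}$.
\end{enumerate}
We start from $L_0:=H_{i\tau}-E$, with the constant $\sigma_0:=\langle V\rangle-E$ and $T_0:=V-\langle V\rangle$. Properties (i)$_0$ and (ii)$_0$ are clear. Property (iii)$_0$ follows from \eqref{eq:moll}, since multiplication by $V*\psi_h$ has bandwidth $h$.

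Suppose that $L_j$ has been constructed. In the next five lemmas we abbreviate
\[
 T:=T_j,\qquad\delta:=\delta_{j+1},\qquad R:=R_{j+1},\qquad\rho:=hR_j,\qquad r:=h^{1/2}R .
\]
Note that $\tau^{1-3\gamma}\le\rho\le r\le\tau^\gamma\rho$. Choose $\varphi\in C^\infty(\mathbb C;[0,1])$ with $\varphi(w)=1$ for $|w|\le1$ and $\varphi(w)=0$ for $|w|\ge2$. Define
\[
 \chi:=\varphi\Bigl(\frac{p_j}\delta\Bigr),\qquad\tchi:=\varphi\Bigl(\frac{p_j}{2\delta}\Bigr),\qquad G:=\frac{1-\chi}{p_j},\qquad Z:=\{|p_j|\le4\delta\}.
\]
Then $\chi\tchi=\chi$, both cutoffs vanish outside $Z$, and $|G|\le\delta^{-1}$. For $g\in\{\chi,\tchi,G\}$, put $g^\flat:=g*\psi_r$. We use the same letters for these symbols and their Fourier multipliers. Each $g^\flat$ has range $r$.

\begin{lem}\label{lem:geom}
The following hold.
\begin{enumerate}
\item[\rm(1)] $\chi-\chi^\flat$, $\tchi-\tchi^\flat$ and $G-G^\flat$ are negligible.
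\item[\rm(2)] $|\theta\cdot\xi|\le C\tau^{2\gamma-1}$ on $Z$, and $|Z|\le C\tau^{d-2}R^{-2}$.
\item[\rm(3)] $\|\1_B\1_Z(D)\|\le Ct/R$ for every ball $B$ of radius $t\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $w:=p_j/\delta$. For $|\xi|\le2\tau$ we have $|\nabla p|\le6\tau$. For $|\xi|>2\tau$ we have $|p_j|\ge|\xi|^2/2$, and so $|\nabla p|\le3|p_j|$. Together with (i)$_j$, this gives
\[
 |\partial^\alpha w|\le C_\alpha(1+|w|)R^{|\alpha|},\qquad|\alpha|\ge1 .
\]
The derivatives of order $k$ of $\varphi(w)$, $\varphi(w/2)$ and $(1-\varphi(w))/w$ are $O((1+|w|)^{-k})$. By the chain rule, $|\partial^\alpha\chi|+|\partial^\alpha\tchi|+\delta|\partial^\alpha G|\le C_\alpha R^{|\alpha|}$. Now apply \eqref{eq:moll}, noting that $R/r=h^{-1/2}$.

(2) On $Z$ we have $|p|\le4\delta_1+C\le C\tau^{2\gamma}$. Taking real and imaginary parts, we get $|\theta\cdot\xi|+\bigl||\xi|-\tau\bigr|\le C\tau^{2\gamma-1}$. In particular, $Z$ lies within distance $1$ of the sphere $\Sigma:=\{\theta\cdot\xi=0,\ |\xi|=\tau\}$.

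Let $\xi_0\in\Sigma$, and let $\xi,\xi'\in B_3(\xi_0)$ satisfy $\xi-\xi'=t_1\xi_0/\tau+t_2\theta$. By (i)$_j$,
\[
 |p_j(\xi)-p_j(\xi')-2\tau(t_1+it_2)|\le C\tau^{1-2\gamma}|\xi-\xi'| .
\]
Hence $|p_j(\xi)-p_j(\xi')|\ge\tau|\xi-\xi'|$. So every two-dimensional plane parallel to $\xi_0$ and $\theta$ meets $Z\cap B_3(\xi_0)$ in a set of diameter at most $8/R$. Fubini's theorem yields
\begin{equation}\label{eq:vol}
 |Z\cap B_{1/t}(\xi)|\le Ct^{2-d}R^{-2}\qquad\text{for all }\xi\in\R^d,\ t\ge1 .
\end{equation}
Since $C\tau^{d-2}$ unit balls cover $Z$, the bound on $|Z|$ follows.

(3) We may assume that $B$ is centered at $0$. Take a Schwartz function $g$ with $|g|\ge1$ on $B_1(0)$ and with $\hat g$ supported in $B_1(0)$. In Fourier variables, $g(\cdot/t)\1_Z(D)$ has the kernel $Ct^d\hat g(t(\xi-\xi'))\1_Z(\xi')$. The integral of its modulus is at most $C$ in $\xi$, and at most $Ct^2R^{-2}$ in $\xi'$ by \eqref{eq:vol}. Schur's test gives (3).
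\end{proof}

\begin{lem}\label{lem:mean}
The operator $\chi\,\EE[T]\,\tchi$ is negligible.
\end{lem}

\begin{proof}
Under {\bf(A)}\ref{A1}(a), $\EE[T]=\langle T\rangle=0$. Under {\bf(A)}\ref{A1}(b), choose $\widehat T\in\M$ of bandwidth $h^J\le\tau^\gamma$ such that $T-\widehat T$ is negligible. The function $y\mapsto U_y\EE[\widehat T]U_y^{-1}$ is $\Z^d$-periodic. Its Fourier coefficient at $m\in2\pi\Z^d$ has the form $e^{im\cdot x}t_m(D)$, and it vanishes for $|m|>\tau^\gamma$. Therefore
\[
 \EE[\widehat T]=\sum_{|m|\le\tau^\gamma}e^{im\cdot x}t_m(D).
\]
The term $m=0$ is $\langle\widehat T\rangle$, which is negligible. For the other terms, \eqref{eq:dio} gives $|\theta\cdot m|\ge c\tau^{-d\gamma}$. Since $(d+2)\gamma<1$, Lemma~\ref{lem:geom}(2) shows that $Z\cap(Z+m)=\emptyset$. Hence $\chi e^{im\cdot x}t_m(D)\tchi=0$.
\end{proof}

Put $X:=\chi^\flat T\tchi^\flat$. This operator has range $3r$. The next lemma is the only place where mixing is used.

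\begin{lem}\label{lem:prob}
For every $x\in\R^d$,
\[
 \PP\bigl(\|\1_{B_{3r}(x)}X\|>\lambda_{j+1}\bigr)\le C\tau^{-s+(3s+a+d)\gamma}.
\]
\end{lem}

\begin{proof}
Let $Q_i:=\rho(\Lambda+i)$ for $i\in\Z^d$, and let $\mathcal I$ be the set of $i$ such that $Q_i$ meets $\overline{B_{4r}(x)}$. Then $\#\mathcal I\le C\tau^{d\gamma}$. Put
\[
 Y_i:=\1_{Q_i}(T-\EE[T]),\qquad X_i:=\chi Y_i\tchi .
\]
By (ii)$_j$, $Y_i=Y_i\1_{Q_i^\rho}$ is centered and $\F_{Q_i^\rho}$-measurable, and $\|Y_i\|\le C\lambda_j$. By Lemmas~\ref{lem:geom}(1) and~\ref{lem:mean}, the norm of $\1_{B_{3r}(x)}(X-\sum_{i\in\mathcal I}X_i)$ is smaller than every power of $\tau$.

Split $\mathcal I$ into $4^d$ classes according to $i$ modulo $4\Z^d$. It suffices to estimate, for one class, the probability of the event
\begin{equation}\label{eq:event}
 \Bigl\|\sum_iX_i\Bigr\|>4^{-d-1}\lambda_{j+1}.
\end{equation}
Within a class, the sets $Q_i^\rho$ are at mutual distance at least $\rho$ and lie in a cube of side $Cr$. Apply {\bf(A)}\ref{A2} to each of them and the union of the preceding ones. It follows that the total variation distance between the law of $(X_i)$ and the product of its marginals is at most
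\[
 C\tau^{d\gamma}(r/\rho)^a\rho^{-s}\le C\tau^{-s+(3s+a+d)\gamma}.
\]
So it remains to estimate the probability of \eqref{eq:event} when each $X_i$ is evaluated at an independent copy of $\omega$.

For any choice of these copies, the operators $Y_i\tchi^2Y_i^*$ act on the mutually orthogonal spaces $L^2(Q_i)$. Likewise the operators $Y_i^*\chi^2Y_i$ act on the mutually orthogonal spaces $L^2(Q_i^\rho)$. Hence Lemma~\ref{lem:geom}(3) gives
\begin{align*}
 \Bigl\|\sum_iX_iX_i^*\Bigr\|&\le\max_i\|Y_i\|^2\|\1_{Q_i^\rho}\tchi\|^2\le\mu^2,\\
 \Bigl\|\sum_iX_i^*X_i\Bigr\|&\le\max_i\|Y_i\|^2\|\chi\1_{Q_i}\|^2\le\mu^2,
\end{align*}
where $\mu:=C\lambda_j\rho/R=C\lambda_{j+1}/h$. Moreover,
\[
 \sum_i\|X_i\|_{\rm HS}^2\le C\lambda_j^2\,\#\mathcal I\,\rho^d|Z|\le\tau^{c_1}\mu^2
\]
for a constant $c_1$. By Lemma~\ref{lem:NCK}, the probability of \eqref{eq:event} is at most $C_m\tau^{c_1}h^{-2m}$. This is $O(\tau^{-s})$ if $m$ is large enough.
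\end{proof}

We now remove the regions where $X$ is large.

\begin{lem}\label{lem:cut}
There is a multiplication operator $\zeta\in\M$ of range $5r$, with $0\le\zeta\le1$ and $\|\partial^\alpha\zeta\|_\infty\le C_\alpha$ for all $\alpha$, such that
\[
 \|\zeta X\|\le C\lambda_{j+1}\qquad\text{and}\qquad\zeta X\simeq X .
\]
\end{lem}

\begin{proof}
Define the random sets
\[
 A:=\{x\mid\|\1_{B_r(x)}X\|\le\lambda_{j+1}\},\qquad B:=\{x\mid\|\1_{B_{3r}(x)}X\|>\lambda_{j+1}\}.
\]
They are jointly measurable and $\Gamma$-covariant. Let $\zeta:=\phi*\1_A$, where $\phi\in C_c^\infty(B_1(0))$ is a probability density. Since $X$ has range $3r$, the function $\zeta$ has range $4r+1\le5r$. The bounds on $\zeta$ and its derivatives are clear.

Tile $\R^d$ by cubes $Q$ of diameter $r/2$. If $\zeta$ does not vanish identically on $Q$, then $Q\subset B_r(x)$ for some $x\in A$. Hence $\|\1_Q\zeta Xu\|\le\lambda_{j+1}\|\1_{Q^{3r}}u\|$ for every $Q$. The sets $Q^{3r}$ have bounded overlap, so summing squares gives $\|\zeta X\|\le C\lambda_{j+1}$.

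For the second assertion, it suffices by Lemma~\ref{lem:geom}(1) to show that $S:=(1-\zeta)\chi$ satisfies $S\simeq0$. The set $B$ contains every point at distance less than $2r$ from $A^c$, and $1-\zeta$ vanishes outside the $1$-neighborhood of $A^c$. Therefore $(1-\zeta)\chi^\flat\1_{B^c}=0$. Since $\chi\tchi=\chi$, the operator
\[
 S-S\1_B\tchi=(1-\zeta)\chi\1_{B^c}\tchi
\]
is negligible. By \eqref{eq:HS}, Lemmas~\ref{lem:geom}(2) and~\ref{lem:prob}, and $R\ge\tau^{1-2\gamma}$,
\[
 \Tr|\1_B\tchi|^2\le|Z|\sup_x\PP(x\in B)\le C\tau^{d-4-s+c_0\gamma}.
\]
Lemma~\ref{lem:rank}(3) gives $\1_B\tchi=S'+S''$ with $S'\simeq0$ and $\|S''\|\le1/2$. Thus $S(1-S'')\simeq0$. Multiplying on the right by $(1-S'')^{-1}$, we obtain $S\simeq0$.
\end{proof}

By \eqref{eq:scales} and (ii)$_j$,
\begin{equation}\label{eq:small}
 \|G\|\,\|T\|\le Ch^{2j}\tau^{-2\gamma}\le\tau^{-\gamma}/2 .
\end{equation}
So $W:=(1+GT)^{-1}$ exists and $\|W\|\le2$. Put $L':=p_j(D)+\chi TW\tchi$.

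\begin{lem}\label{lem:step}
On $H^2(\R^d)$ we have
\begin{equation}\label{eq:fesh}
 1=WGL_j+W\chi,\qquad L'\chi=\chi(1-TWG)L_j .
\end{equation}
If $j\le J-2$, there is an operator $L_{j+1}\simeq L'$ satisfying {\rm(i)}$_{j+1}$--{\rm(iii)}$_{j+1}$.
\end{lem}

\begin{proof}
The first identity follows from $GL_j=1+GT-\chi$. It implies the second one, because
\[
 L'\chi=\chi p_j(D)+\chi TW\chi=\chi p_j(D)+\chi T(1-WGL_j).
\]
Next let $k:=\lceil\log\tau\rceil$ and
\[
 T':=\zeta X+\sum_{l=1}^k\chi^\flat T(-G^\flat T)^l\tchi^\flat .
\]
By \eqref{eq:small}, the part of the Neumann series of $W$ beyond order $k$ is negligible. Lemmas~\ref{lem:geom}(1) and~\ref{lem:cut} therefore give $T'\simeq\chi TW\tchi$ and
\[
 \|T'\|\le C\lambda_{j+1}+C\lambda_j\tau^{-\gamma}\le C\lambda_{j+1}.
\]
The operator $T'$ has range $(2k+8)r\le hR_{j+1}$. Write $\langle T'\rangle=t(D)$ and set
\[
 \sigma_{j+1}:=\sigma_j+t,\qquad T_{j+1}:=T'-t(D).
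\]
Then $L_{j+1}=p_j(D)+T'\simeq L'$, and (ii)$_{j+1}$ holds. Property (i)$_{j+1}$ follows from \eqref{eq:Bern}, since
\[
 \lambda_{j+1}\le1,\qquad\lambda_{j+1}hR_{j+1}=h^{2j+3}\tau^{1-3\gamma}\le\tau^{1-2\gamma},\qquad hR_{j+1}\le R_{j+2}.
\]
Under {\bf(A)}\ref{A1}(b), replace each factor $T$ in $T'$ by its approximation from (iii)$_j$, and replace $\zeta$ by $\zeta*\psi_h$. By \eqref{eq:moll} and \eqref{eq:small}, this changes $T'$ by a negligible operator. The result has bandwidth $(k+1)h^{j+1}+h\le h^{j+2}$. Since $t(D)$ has bandwidth $0$, (iii)$_{j+1}$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th4}]
Lemma~\ref{lem:step} defines $L_0,\dots,L_{J-1}$. We show by downward induction on $j$ that
\begin{equation}\label{eq:back}
 \G_jL_j\simeq1\qquad\text{for some }\G_j\in\M\text{ with }\|\G_j\|\le C\tau^{J\gamma}.
\end{equation}
Below, $\chi,G,T,W,L'$ are the objects attached to the index $j$.

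For $j=J-1$, Lemma~\ref{lem:geom}(2) and the choice of $J$ give
\[
 \rk\chi\le|Z|\le C\tau^{d-4-2(J-3)\gamma}\le C\tau^{d-4-s}.
\]
So $\chi\simeq0$, and \eqref{eq:fesh} gives \eqref{eq:back} with $\G_{J-1}:=WG$.

Suppose that \eqref{eq:back} holds for $j+1$. Then $\G_{j+1}L'\simeq1$. Since $\chi$ maps $L^2(\R^d)$ into $H^2(\R^d)$, the second identity in \eqref{eq:fesh} yields
\[
 \chi\simeq\G_{j+1}L'\chi=\G_{j+1}\chi(1-TWG)L_j .
\]
Inserting this into the first identity, we get $\G_jL_j\simeq1$ for
\[
 \G_j:=WG+W\G_{j+1}\chi(1-TWG).
\]
The bound on $\|\G_j\|$ follows from $\|G\|\le\tau^{J\gamma}$ and \eqref{eq:small}.

Since $L_0=H_{i\tau}-E$ and $c_0\gamma<\eta$, the case $j=0$ proves the theorem with $b:=J\gamma+1$.
\end{proof}

\subsection{Proofs of Theorems \ref{Th1}, \ref{Th2} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorems~\ref{Th1} and~\ref{Th2}]
Choose $\eta>0$ with $\kappa=1-(d+\eta)/(s+4)$, and put $\tau:=(\log\eps^{-1})^{1/(s+4)}$. If $\eps$ is small, Theorems~\ref{Th3} and~\ref{Th4} give, uniformly in $E\in I$,
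\[
 n([E-\eps,E+\eps])\le C\Bigl(\tau^{d-4-s+\eta}+\frac{\tau^d\log\tau}{\tau^{s+4}}\Bigr)\le C(\log\eps^{-1})^{-\kappa}.
\]
For the remaining $\eps$, the bound holds because $n$ is finite on bounded sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Choose $s\ge0$ so large that $1-d/(s+4)>\kappa$.
\end{proof}

\section{Examples}\label{sec:ex}
We use the following observation. Suppose that, outside an event of probability $q$, the restrictions $V|_A$ and $V|_B$ agree with two independent random fields. Then $\beta(\F_A,\F_B)\le3q$.

\begin{ex}[Boolean models with heavy-tailed radii]
Let $(x_i)$ be a homogeneous Poisson process with independent, identically distributed marks $\varrho_i\ge0$. Assume $\PP(\varrho_1>t)\le Ct^{-d-s}$ for some $s>0$. Let $V:=v\1_O$, where $v\in\R$ and $O:=\bigcup_iB_{\varrho_i}(x_i)$.

For $A,B$ as in {\bf(A)}\ref{A2}, the expected number of balls meeting both sets is at most
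\[
 C\,\EE\bigl[(\ell+2\varrho_1)^d\,;\,\varrho_1\ge r/2\bigr]\le C(\ell/r)^dr^{-s}.
\]
The balls meeting only $A$ are independent of those meeting only $B$. Hence {\bf(A)}\ref{A2} holds, and Theorem~\ref{Th1} applies whenever $s>d-4$. This potential is discontinuous, takes two values, and may have polynomially decaying correlations.
\end{ex}

\begin{ex}[Poisson--Voronoi media]
Let $V$ be constant on each cell of a Poisson--Voronoi tessellation, with bounded, independent and identically distributed values. Outside an event of probability $C(\ell/r)^de^{-cr^d}$, every point of a given cube of side $\ell$ has a nucleus within distance $r/3$. Then $V|_A$ and $V|_B$ are determined by the marked process in the disjoint sets $A^{r/3}$ and $B^{r/3}$. So Corollary~\ref{cor} applies in every dimension.
\end{ex}

\begin{ex}[Functions of Gaussian fields]
Let $g$ be a continuous stationary Gaussian field with compactly supported covariance, and let $F:\R\to\R$ be bounded and Borel. Then $V:=F(g)$ has a finite range of dependence, and Corollary~\ref{cor} applies. This includes the indicator functions of the excursion sets of $g$.
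\end{ex}

\begin{ex}[Alloy and displacement models with dependent parameters]
Let $V_0$ be smooth and $\Z^d$-periodic, let $u\in C_c^\infty(\R^d)$ be real, and put
\[
 V(x):=V_0(x)+\sum_{k\in\Z^d}q_k\,u(x-k-y_k).
\]
Here $(q_k,y_k)_{k\in\Z^d}$ is a bounded stationary field with values in $\R\times\R^d$. Assume that it satisfies the inequality in {\bf(A)}\ref{A2} for subsets of $\Z^d$, with $s>d-4$. Since $V|_A$ depends only on the sites within a bounded distance of $A$, the potential $V$ satisfies {\bf(A)}\ref{A1}(b) and {\bf(A)}\ref{A2}. By Theorem~\ref{Th2}, its IDS is log-H\"older continuous at all energies. In contrast to Theorem~\ref{thm:CHK}, $u$ may change sign, and the parameters may be dependent and have atoms.
\end{ex}

\begin{thebibliography}{99}
\bibitem{AH} S.~Agmon and L.~H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. \textbf{30} (1976), 1--38.
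\bibitem{BCFS} V.~Bach, T.~Chen, J.~Fr\"ohlich and I.~M.~Sigal, \emph{Smooth Feshbach map and operator-theoretic renormalization group methods}, J. Funct. Anal. \textbf{203} (2003), 44--92.
\bibitem{BDH} A.~Black, R.~Drogin and F.~Hern\'andez, \emph{Tail bounds for the Dyson series of random Schr\"odinger equations}, arXiv:2502.02566.
\bibitem{BK} J.~Bourgain and A.~Klein, \emph{Bounds on the density of states for Schr\"odinger operators}, Invent. Math. \textbf{194} (2013), 41--72.
\bibitem{Bra} R.~C.~Bradley, \emph{Basic properties of strong mixing conditions. A survey and some open questions}, Probab. Surv. \textbf{2} (2005), 107--144.
\bibitem{Br} L.~G.~Brown, \emph{Lidskii's theorem in the type II case}, in: Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986, 1--35.
\bibitem{CHK} J.-M.~Combes, P.~D.~Hislop and F.~Klopp, \emph{An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schr\"odinger operators}, Duke Math. J. \textbf{140} (2007), 469--498.
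\bibitem{CS1} W.~Craig and B.~Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. \textbf{50} (1983), 551--560.
\bibitem{CS2} W.~Craig and B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983), 207--218.
\bibitem{FST} J.~Feldman, M.~Salmhofer and E.~Trubowitz, \emph{Perturbation theory around nonnested Fermi surfaces. I}, J. Statist. Phys. \textbf{84} (1996), 1209--1336.
\bibitem{GK} F.~Germinet and A.~Klein, \emph{A comprehensive proof of localization for continuous Anderson models with singular random potentials}, J. Eur. Math. Soc. \textbf{15} (2013), 53--143.
\bibitem{HT} B.~Haberman and D.~Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. \textbf{162} (2013), 497--516.
\bibitem{HK} P.~D.~Hislop and F.~Klopp, \emph{The integrated density of states for some random operators with nonsign definite potentials}, J. Funct. Anal. \textbf{195} (2002), 12--47.
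\bibitem{LP} F.~Lust-Piquard, \emph{In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{303} (1986), 289--292.
\bibitem{Si} B.~Simon, \emph{Schr\"odinger operators in the twenty-first century}, in: Mathematical Physics 2000, Imperial College Press, 2000, 283--288.
\bibitem{SU} J.~Sylvester and G.~Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. \textbf{125} (1987), 153--169.
\bibitem{Th} L.~E.~Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. \textbf{33} (1973), 335--343.
\end{thebibliography}
\end{document}
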